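\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\SB}{{\mathscr B}}
\newcommand{\SH}{{\mathscr H}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
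\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Tian-Yau-Zelditch expansion on degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a two-term Tian-Yau-Zelditch expansion for the Bergman measures of projective varieties with arbitrary singularities. The remainder is $O(m^{n-2}(\log m)^2)$, uniformly over all varieties of bounded degree and over all fibers of a degeneration, including the non-reduced ones. The second coefficient is half the scalar curvature plus an explicit measure on the singularities of codimension one. In general no third term can be added uniformly. The proof also gives a uniform partial $C^0$-estimate and uniform exponential decay off the diagonal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a polarized manifold $(X,L)$ of dimension $n$, the Bergman kernel $\rho_m$ of $L^m$ is a density whose integral is $h^0(X,L^m)$. Beginning with Tian \cite{tia90}, the works \cite{cat99,zel98,lu00,dlm06} established the Tian-Yau-Zelditch expansion
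$$\rho_m=m^n+\tfrac12 S\,m^{n-1}+O(m^{n-2}),$$
where $S$ is the scalar curvature. This is a local form of the Riemann-Roch theorem, and its second term is what connects Bergman kernels with canonical metrics and stability \cite{don01}. It holds uniformly in smooth families; see \cite{mm07,mz23}.

In questions of moduli and stability one has to let $X$ degenerate. Under a lower Ricci bound and non-collapsing, one has the partial $C^0$-estimate \cite{ds14,ls22} and uniform $L^p$ convergence of the leading term \cite{zho21}. An algebraic degeneration with the induced metric has no lower Ricci bound in general, and much less is known. On a fixed normal space, $\frac1m\log\rho_m\to0$ in $L^1$ \cite{cmm17}. On a fixed singular variety, the leading term holds weakly \cite{fin25}. The full expansion is available away from the singular set \cite{hm14}, also along test configurations \cite[Section 4.5]{fin23}, and near special singularities such as orbifold points \cite{dlm06} and punctures \cite{amm21}. Wang and Zhou \cite{wz23} defined a fiberwise Bergman kernel on non-reduced fibers, characterized its continuity, and proved that $\int_{\CX_t}|\log\rho_m|\,\omega^n=o(m)$ locally uniformly in $t$.

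These results leave open whether the expansion itself, with its scalar curvature term, survives across arbitrary singularities and uniformly in a degeneration. We show that it does, in the sense of distributions.

Here is the setting. A {\it branchvariety} \cite{ak10} is, for us, a reduced projective scheme $X$ of pure dimension $n\ge1$ with a finite morphism $\iota:X\to\IP^N$. Subvarieties are the main examples, and the others are needed for non-reduced fibers. Let $\SB$ be the class of all branchvarieties whose Hilbert polynomial lies in a given finite set. One such class contains all reduced subschemes of pure dimension $n$ and degree at most a given number \cite{kle71}. Let $\SH$ be a $C^\infty$-compact set of metrics $h$ on $\CO_{\IP^N}(1)$ with $\omega=c_1(h)>0$. A constant is called {\it uniform} if it depends only on $\SB$ and $\SH$.

Put $L=\iota^*\CO(1)$ and $dV=\iota^*\omega^n/n!$. Let $K_m(x,x')$ be the reproducing kernel of $H^0(X,L^m)$ for the norm $\int_X|s|^2_{h^m}dV$, and let $\rho_m(x)=|K_m(x,x)|$. On the set $X^\circ$ of smooth points where $\iota$ is an immersion, define $S$ by $S\,dV=\Ric(\omega)\wedge\omega^{n-1}/(n-1)!$.

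Let $D\subset X$ be a prime divisor. Denote by $\delta_D$ the length of $\widetilde\CO_X/\CO_X$ at its generic point, where $\widetilde\CO_X$ is the normalization. Near a general point of $D$, the normalization is a disjoint union of smooth branches. Let $e_j-1$ be the order of vanishing of $\Lambda^nd\iota$ along $D$ on the $j$-th branch. For a subvariety, $\delta_D$ and the $e_j$ are the delta invariant and the branch multiplicities of a transversal curve. We define the {\it scalar curvature measure}
\begin{equation}\label{sdef}
\fs_X=\frac12S\,dV-\sum_D\gamma_D\,[D]\wedge\frac{\omega^{n-1}}{(n-1)!},\qquad \gamma_D=\delta_D+\frac12\sum_j(e_j-1).
\end{equation}
The sum is finite, and it vanishes for normal subvarieties. We will see that $S$ is integrable.

\begin{thm}\label{main}
There are an integer $p=p(N)$ and uniform constants $m_0,C$ such that, for all $X\in\SB$, $h\in\SH$, $m\ge m_0$ and $f\in C^\infty(\IP^N)$,
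\begin{equation}\label{expansion}
\left|\int_Xf\rho_m\,dV-m^n\int_Xf\,dV-m^{n-1}\int_Xf\,d\fs_X\right|\le C\,m^{n-2}(\log m)^2\,\|f\|_{C^p}.
\end{equation}
\end{thm}

\begin{rmk}\rm
The number of terms is optimal. For conics degenerating to two lines, each fiber has a third coefficient, but this coefficient jumps at the singular fiber (Section \ref{conics}). Hence no expansion has a uniform remainder $o(m^{n-2})$. We do not know whether the logarithms in \eqref{expansion} can be removed. To our knowledge, the second term is new even for one fixed variety with general singularities.
\end{rmk}

The proof rests on the following estimates, which hold up to and on the singular set. We write $d(x,x')$ for the Fubini-Study distance between $\iota(x)$ and $\iota(x')$.

\begin{thm}\label{pointwise}
There are uniform constants $m_0,C,c>0$ such that, for $m\ge m_0$,
\begin{enumerate}
\item $c\,m^n\le\rho_m\le m^n+Cm^{n-1}$ on $X$;
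\item $\int_X|\rho_m-m^n|\,dV\le Cm^{n-1}$;
\item $|K_m(x,x')|\le Cm^ne^{-c\sqrt m\,d(x,x')}$ for all $x,x'\in X$.
\end{enumerate}
\end{thm}

Now let $\CX\subset\IP^N\times\Sigma$ be a closed normal subspace, flat over a Riemann surface $\Sigma$, with fibers of pure dimension $n$ and reduced general fibers. Projective elliptic surfaces and normal very ample test configurations are examples. Let $h$ be a smooth metric on $\CO(1)$ over $\IP^N\times\Sigma$, positively curved on every $\IP^N\times\{t\}$. Let $\rho_m$ be the fiberwise Bergman kernel of \cite[Definition 2.3]{wz23}, normalized by $dV$. Integrals over the fibers $\CX_t$ are taken with multiplicities.

\begin{cor}\label{families}
There is a weakly continuous family of signed measures $\fs_t$ on the fibers $\CX_t$, given by \eqref{sdef} on the reduced ones, with the following property. For $t$ in a compact subset of $\Sigma$ and $m\ge m_0$, the estimate \eqref{expansion} holds on $\CX_t$, and
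$$\sup_{\CX_t}\Big|\log\frac{\rho_m}{m^n}\Big|\le C,\qquad \int_{\CX_t}\Big|\log\frac{\rho_m}{m^n}\Big|\,dV\le\frac Cm,$$
with $m_0$ and $C$ independent of $t$. In particular, the normalized Fubini-Study currents converge to $\omega$ at the uniform rate $O(m^{-2})$.
\end{cor}

\begin{rmk}\rm
Unlike \cite{wz23}, we assume that $h$ is smooth and comes from $\IP^N$. On a submanifold, every smooth positively curved metric on $L$ is of this kind \cite{cgz13}. The continuity of $\fs_t$ is in the spirit of Langevin's theorem \cite{lan79} on the concentration of curvature at a singular point.
\end{rmk}

The usual proofs of the expansion use the spectral gap of the Kodaira Laplacian, and this gap closes in degenerations. We replace that operator by a sum of local Bergman projections, for which we prove a uniform gap. The proof uses syzygy bundles with metrics adapted to the scale $m^{-1/2}$. This device is due to Ding, Fang and Tang \cite{dft26}, who used it for a fixed ideal and the ambient norm to prove the Arveson-Douglas conjecture; see also \cite{bd26}. To reach the $L^2$-norm on $X$ itself, we combine it with the properness of the moduli of branchvarieties and a trace argument.

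The main step is then to show that $\int f\rho_m\,dV$ is almost a polynomial in $m$, without any description of the kernel near the singularities. Its derivatives with respect to the weight are cumulants, as in random matrix theory \cite{ahm11}. They are local, and they almost vanish on pluriharmonic functions. We show that this forces their leading parts to be alternating forms on $\IC^N$, which vanish in degree above $N$. Differentiating in $m$ was suggested by St\v reda's formula \cite{str82} for the Hall conductance.

Section \ref{prelim} collects basic facts on branchvarieties. Theorem \ref{pointwise} is proved in Section \ref{localization} and Theorem \ref{main} in Section \ref{uniform}. Section \ref{applications} contains the proof of Corollary \ref{families}, two further applications, and the example of conics.

\section{Bergman kernels on branchvarieties}\label{prelim}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and locally $h=e^{-\phi}$, so that $\omega=dd^c\phi$. The letters $C,c$ denote positive uniform constants, and $m$ is always larger than a uniform constant. Let $B(y,r)$ be the Fubini-Study ball in $\IP^N$ and $X(y,r)=\iota^{-1}B(y,r)$. For $x\in X$ we abbreviate $X(\iota(x),r)$ to $X(x,r)$. Functions on $\IP^N$ are also regarded as functions on $X$.

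\begin{lem}\label{parameter}
There are a smooth projective variety $T$, possibly disconnected, and a finite morphism $\CY\to\IP^N\times T$ with $\CY$ flat over $T$, whose fibers $Y_t$ are exactly the members of $\SB$, possibly with repetitions.
\end{lem}
\begin{proof}
Branchvarieties of pure dimension $n$ with a fixed Hilbert polynomial form a proper stack \cite[Theorem 0.4]{ak10}. By Chow's lemma \cite{ols05}, a projective scheme surjects onto it. Resolve the singularities of this scheme.
\end{proof}

Hence the sheaves $\iota_*\CO_X$ have bounded Castelnuovo-Mumford regularity, and $h^0(X,L^m)$ is given by the Hilbert polynomial for uniformly large $m$. Moreover, the integral over $Y_t$ of a continuous form is continuous in $t$ \cite[Theorem 3.3.2]{kin71}.

\begin{lem}\label{meanvalue}
The following hold.
\begin{enumerate}
\item $\Vol\,X(y,r)\le Cr^{2n}$.
\item If $s$ is a holomorphic section of $L^m$ on $\Omega=X(x,\frac12m^{-1/2})$, then $|s(x)|^2\le Cm^n\int_\Omega|s|^2dV$.
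\item $\rho_m\le m^n+Cm^{n-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose coordinates centered at $\iota(x)$ and a frame in which $\phi=\pi|z|^2+O(|z|^4)$. Let $dV_0$ be the Euclidean volume form on $X$. For a local holomorphic function $g$, the current $\iota_*(|g|^2[X])$ is positive and has positive $dd^c$. By \cite{sko82}, the ratio
$$\frac{n!}{\pi^nr^{2n}}\int_{X\cap\{|z|<r\}}|g|^2dV_0$$
is nondecreasing in $r$. Its limit at $0$ is at least $|g(x)|^2$. This gives (1) and (2).

For $|z|<r_0$ we have $e^{-m\phi}dV\ge w(|z|)\,dV_0$, where $w(r)=(1-Cr^2)e^{-m(\pi r^2+Cr^4)}$ is positive and decreasing. Integrating over the level sets of $w$, we get
$$\|s\|^2\ge|s(x)|^2\int_{\{z\in\IC^n:|z|<r_0\}}w(|z|)\,dV_0\ge|s(x)|^2m^{-n}(1-C/m),$$
which is (3).
\end{proof}

The next lemma says that $X$ is regular at scale $r$ outside a set of volume $O(r^2)$.

\begin{lem}\label{radius}
Let $U$ be a ball in a standard chart $\IC^N\subset\IP^N$. There is a measurable function $\varrho:\iota^{-1}U\to[0,1]$ with $\Vol\{\varrho<r\}\le Cr^2$ and the following property. If $\varrho(x)>0$, there is a coordinate projection $\pr:\IC^N\to\IC^n$ such that, over the ball of radius $\varrho(x)$ around $\pr(\iota(x))$, the connected component $\Gamma$ of $X$ containing $x$ is mapped by $\iota$ isomorphically onto the graph of a holomorphic map $F$ with $|dF|\le C$.
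\end{lem}
\begin{proof}
For each coordinate projection, choose an algebraic hypersurface $H_\pr\subset\IC^n$ with two properties. First, $\pr\circ\iota$ is a finite unramified covering over the complement of $H_\pr$. Second, over this complement each slope $\partial F_j/\partial z_i$ is, on each irreducible component, either constant or omits the values $0$ and $1$. By Noetherian induction on $T$, we may take $\deg H_\pr\le C$.

Put $\varrho=0$ outside $X^\circ$. For $x\in X^\circ$, choose $\pr$ corresponding to the largest Pl\"ucker coordinate of the tangent space. Then all slopes at $x$ have modulus at most $1$. Put $\varrho(x)=\frac12\min\{1,\mathrm{dist}(\pr(\iota(x)),H_\pr)\}$. Schottky's theorem, applied on the discs through the center, gives $|dF|\le C$ on $\Gamma$.

On the set where a given $\pr$ is chosen, $dV$ is at most $C$ times the pull-back of Lebesgue measure. The map $\pr\circ\iota$ has bounded degree, and the $r$-neighbourhood of $H_\pr$ meets a fixed ball in volume at most $Cr^2$. The volume bound follows.
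\end{proof}

Finally, we recall the smooth expansion \cite[Theorems 4.1.1 and 4.1.2]{mm07}. On a compact polarized manifold, the Bergman function of the weight $h^me^{-w}$ satisfies
\begin{equation}\label{tyz}
\rho_m\frac{\omega^n}{n!}=m^n\frac{\omega^n}{n!}+m^{n-1}\Big(\frac12\Ric(\omega)+dd^cw\Big)\wedge\frac{\omega^{n-1}}{(n-1)!}+O(m^{n-2}).
\end{equation}
The remainder is uniform when the data are bounded in $C^\infty$ and $\omega$ is bounded below. The same is true after differentiation in parameters.

\section{The localization of Bergman kernels}\label{localization}

We begin with a local statement on division with parameters.

\begin{lem}\label{douady}
Let $(\CL_j,d_t)_{j\ge0}$ be a finite complex of free sheaves on a neighbourhood $U$ of a point $y$ of a complex manifold, depending holomorphically on a parameter $t$. Suppose that it is exact in positive degrees for $t=t_0$. Then there are a constant $A$ and a neighbourhood $U'$ of $y$ with the following property. For $t$ near $t_0$ and $j\ge1$, every $e\in d_t(\CL_j(U))$ equals $d_te'$ on $U'$, with $\sup_{U'}|e'|\le A\sup_U|e|$.
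\end{lem}
\begin{proof}
For a compact polydisc $K$, let $B_j$ be the Banach space of sections of $\CL_j$ that are continuous on $K$ and holomorphic inside. By Douady's theorem on privileged neighbourhoods \cite[\S7]{dou66}, we can choose a neighbourhood $K\subset U$ of $y$ and bounded operators $\eta:B_{j-1}\to B_j$ such that $d_{t_0}\eta+\eta d_{t_0}=1$ on $B_j$ for $j\ge1$. For $t$ near $t_0$, the operator $A_t=d_t\eta+\eta d_t$ has a bounded inverse on these spaces, and it commutes with $d_t$. If $e=d_te''$, then $e'=A_t^{-1}\eta e=e''-d_tA_t^{-1}\eta e''$ is as required.
\end{proof}

Write $\IP^N$ as the space of lines in $W=\IC^{N+1}$. Fix $b$ such that $\iota_*\CO_X$ is $b$-regular for all $X\in\SB$. The module $\bigoplus_{j\ge b}H^0(X,L^j)$ has a linear resolution \cite{eg84}. This gives an exact sequence
$$0\to E_{N+1}\xrightarrow{d}\cdots\xrightarrow{d}E_0\xrightarrow{d}E_{-1}=\iota_*\CO_X\to0,\qquad E_j=V_j\otimes\CO(-b-j).$$
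Here $V_0=H^0(X,L^b)$, and $V_j\subset V_{j-1}\otimes W^*$ is the space of linear syzygies. The dimensions of the $V_j$ are determined by the Hilbert polynomial, so these spaces form vector bundles over $T$.

A positive Hermitian form $q$ on $W$ defines Fubini-Study data $h_q,\omega_q$. These define an $L^2$-norm on $V_0$, and hence a norm $|\cdot|_q$ on each $V_j\subset V_0\otimes(W^*)^{\otimes j}$. We get $L^2$-norms for local sections of $E_j$, by integrating over $\IP^N$ if $j\ge0$ and over $X$ if $j=-1$.

\begin{lem}\label{lifting}
There are uniform constants $\theta,C$ such that the following holds for all $X\in\SB$, all $q$ and all $j\ge0$. Every section $e$ of the sheaf $d(E_j)$ over an $\omega_q$-ball of radius $\frac1{10}$ equals $de'$ on the concentric ball of radius $\theta$, with $\|e'\|\le C\|e\|$.
\end{lem}
\begin{proof}
Since $\SB$ is invariant under $GL(W)$, we may assume that $q$ is the standard form. The norms on $V_j$ are then continuous over $T$. As $\IP^N\times T$ is compact, it suffices to work near one point $(y,t_0)$. For $j\ge1$, the claim follows from Cartan's Theorem B, Lemma \ref{douady} and the interior estimates for holomorphic functions.

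Let $j=0$. Choose a small polydisc $\Delta'\times\Delta''\subset\IC^n\times\IC^{N-n}$ around $y$ and a neighbourhood $T'$ of $t_0$, such that the part of $\CY$ over $\Delta'\times\Delta''\times T'$ is finite over $\Delta'\times T'$. Let $\CG$ be the direct image of its structure sheaf. After shrinking, $\CG$ has a finite free resolution $\CL_\bullet$ with bounded generators $g_1,\dots,g_a$, and these lift to sections of $E_0$ near $(y,t_0)$. Consider
$$\tau:\CG\to\CO_{\Delta'\times T'}^{\,a},\qquad\tau(s)=(\mathrm{Tr}(sg_1),\dots,\mathrm{Tr}(sg_a)),$$
where the trace is the sum over the sheets.

Each $Y_t$ is reduced and of pure dimension $n$. It is therefore unramified over a dense open subset of $\Delta'$, where the trace form is nondegenerate, and so $\tau_t$ is injective. By flatness, $\CL_\bullet$ restricts to a resolution for each $t$. Thus the complex $\CL_\bullet\to\CO^a$ satisfies the hypothesis of Lemma \ref{douady}. The mean value inequality on $\Delta'$ bounds $|\tau_t(s)|$ near $y$ by a constant times the $L^2$-norm of $s$ on $Y_t$. Lemma \ref{douady} and the injectivity of $\tau_t$ now give $s=\sum f_ig_i$ near $y$, with holomorphic $f_i$ bounded in the same way. Replace the $g_i$ by their lifts.
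\end{proof}

Let $P_m$ be the orthogonal projection of $L^2(X,L^m)$ onto $H^0(X,L^m)$. Put $r=Rm^{-1/2}$, where $R$ is a uniform constant fixed below. Let $\{y_\alpha\}$ be a maximal $r$-separated subset of $\IP^N$, and let $P_\alpha$ be the Bergman projection of $\Omega_\alpha=X(y_\alpha,2r)$.

\begin{prop}\label{gap}
Every $u\in L^2(X,L^m)$ satisfies
$$\|u-P_mu\|^2\le C\sum_\alpha\|u-P_\alpha u\|^2_{L^2(\Omega_\alpha)}.$$
\end{prop}
\begin{proof}
For $y\in\IP^N$, represented by a unit vector, let
$$q_y(v)=r^{-2}|v|^2-(r^{-2}-1)|\la v,y\ra|^2.$$
We have $|\la v,y\ra|^2\le q_y(v)$, and $|\la v,y'\ra|^2\le r^2q_y(v)$ for unit vectors $y'\perp y$. Hence the derivatives of $q_y$ in $y$ of order $i=1,2$ are bounded by $Cr^{-i}q_y$. By homogeneity under $GL(W)$, the derivatives of $h_q$ and $\omega_q$ in $q$ are bounded relative to $h_q$ and $\omega_q$ themselves. So the derivatives of $|\cdot|^2_{q_y}$ on $V_j$ are bounded by $Cr^{-i}|\cdot|^2_{q_y}$. Thus $y\mapsto|\cdot|_{q_y}$ is a Hermitian metric on the trivial bundle $V_j$ with curvature at most $Cr^{-2}=Cm/R^2$. It varies by a bounded factor on balls of radius $4r$.

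Give $E_j(m)=V_j\otimes\CO(m-b-j)$ the product of this metric with the power of $h$. Fix $R$ so large that $E_j(m)\otimes K_{\IP^N}^{-1}$ has Nakano curvature at least $m\omega/2$. By H\"ormander's estimate \cite[Chapter VIII]{dem12}, every $\bar\partial$-closed $(0,i)$-form $\zeta$ with values in $E_j(m)$, $i\ge1$, is $\bar\partial\xi$ with $\|\xi\|\le Cr\|\zeta\|$.

Normalize the $L^2$-norms by using $r^{-2}\omega$ in place of $\omega$. On $B(y,4r)$, the data $(h_{q_y},\omega_{q_y})$ are uniformly equivalent to $(h,r^{-2}\omega)$, and $\CO(m)$ has a holomorphic frame of norm comparable to $1$. Put $\CZ_j=d(E_j(m))$. Apply Lemma \ref{lifting} to $q_y$, with $r$ replaced by a fixed fraction of itself. It shows that sections of $\CZ_j$ on a ball of radius $\kappa r$, $\kappa\le2$, lift to $E_j(m)$ on a proportionally smaller ball, with a bound depending only on $\kappa$. The maps $d$ are bounded in the same sense, by the definition of the norms.

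Let $\CU_l$ be the cover of $\IP^N$ by the balls of radius $2\varepsilon^lr$ around a maximal $\varepsilon^lr$-separated set, with $\CU_0=\{B(y_\alpha,2r)\}$. These covers have bounded multiplicity. For a small uniform $\varepsilon$, a large concentric multiple of each ball of $\CU_{l+1}$ lies in a ball of $\CU_l$. Hence liftings, the maps $d$ and local solutions of $\bar\partial$ can be applied to cochains with uniform bounds, at the cost of passing from $\CU_l$ to $\CU_{l+1}$.

Call one of our sheaves {\it acyclic with bounds} if for all $l$ and $i\ge1$ there are uniform $l',C$ such that every $i$-cocycle $\gamma$ on $\CU_l$ becomes, on $\CU_{l'}$, the coboundary of a cochain of $L^2$-norm at most $C\|\gamma\|$. The sheaves $E_j(m)$, $j\ge0$, have this property. This follows from the estimate above and the usual proof of the Dolbeault isomorphism, with partitions of unity of gradient $O(1/r)$; compare \cite[Section 7.6]{hor73}.

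The property is trivial for $\CZ_{N+2}=0$. Suppose that it holds for $\CZ_{j+1}$, and let $\gamma$ be a cocycle in $\CZ_j$. Lift it as $\gamma=de$. The coboundary $\delta e$ is a cocycle in $\CZ_{j+1}$, so $\delta e=\delta e_1$ with $e_1$ in $\CZ_{j+1}$. Then $e-e_1=\delta e_2$, and $\gamma=\delta(de_2)$, with bounds at each stage. By induction, $\CZ_0=\iota_*L^m$ is acyclic with bounds.

Apply this to the cocycle $P_\alpha u-P_\beta u$. Its squared norm is at most $C$ times the sum in the statement. Subtracting the resulting $0$-cochain from $(P_\alpha u)$ gives a global holomorphic section at the required distance from $u$.
\end{proof}

For a bounded real function $v$ on $X$, let $K^v$ and $\rho^v$ be the Bergman kernel and function for the weight $h^me^{-v}$, with norms measured in this weight. For an open set $\Omega\subset X$, let $\rho^v_\Omega$ be the Bergman function of the $L^2$ holomorphic sections on $\Omega$.

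\begin{prop}\label{local}
With constants that also depend on a bound for $|v|$, the following hold.
\begin{enumerate}
\item $|K^v(x,x')|\le Cm^ne^{-c\sqrt m\,d(x,x')}$.
\item Suppose that $x\in\Omega$, that $r'\ge m^{-1/2}$, and that $\Omega\cap X(x,r')$ is closed in $X(x,r')$. Then $|\rho^v(x)-\rho^v_\Omega(x)|\le Cm^ne^{-c\sqrt m\,r'}$.
\end{enumerate}
\end{prop}
\begin{proof}
Both sides of Proposition \ref{gap} are built from distances to subspaces, so it remains true for the new weight. Let $P$ and $P_\alpha$ be the new projections, and let $M$ be the multiplicity of the cover. Put
$$\Box=M^{-1}\sum_\alpha\mathbf 1_{\Omega_\alpha}(1-P_\alpha)\mathbf 1_{\Omega_\alpha}.$$
This self-adjoint operator has kernel $H^0(X,L^m)$ and spectrum in $\{0\}\cup[c,1]$. Therefore $\|P-(1-\Box)^j\|\le e^{-cj}$.

The operator $\Box$ enlarges supports by at most $4r$. Hence $\|\mathbf 1_AP\mathbf 1_{A'}\|\le Ce^{-c\sqrt m\,d(A,A')}$ for measurable sets $A,A'$. Lemma \ref{meanvalue}(2), used in both variables, gives (1).

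If $u\in L^2$ is holomorphic on $X(x,r')$, then $(1-\Box)^ju=u$ on $X(x,r'-4rj)$. Hence the $L^2$-norm of $Pu-u$ on $X(x,r'/2)$ is at most $Ce^{-c\sqrt m\,r'}\|u\|$. Take for $u$ the extremal section for $\rho^v_\Omega(x)$, extended by zero. By Lemma \ref{meanvalue}(2), we get $\rho^v(x)^{1/2}\ge\rho^v_\Omega(x)^{1/2}-Cm^{n/2}e^{-c\sqrt m\,r'}$. Since $\rho^v(x)\le\rho^v_\Omega(x)\le Cm^n$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Part (3) and the upper bound in (1) are already proved. On $\Omega=X(x,r_0)$, with $r_0$ small and uniform, $L$ has a frame $e$ with $|e(x)|=1$ and $|e|^2\le e^{-c\,d(x,\cdot)^2}$. By Lemma \ref{meanvalue}(1), $\|e^m\|^2\le Cm^{-n}$. So $\rho_\Omega(x)\ge cm^n$, and Proposition \ref{local}(2) gives the lower bound. Finally, the nonnegative function $m^n+Cm^{n-1}-\rho_m$ has integral $O(m^{n-1})$, because $\int\rho_m\,dV=h^0(X,L^m)$. This gives (2).
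\end{proof}

\section{Uniform expansion of Bergman measures}\label{uniform}

This section is devoted to the proof of Theorem \ref{main}. By a partition of unity, we may assume that $f$ has compact support in a ball $U$ of a standard chart $\IC^N$. Let $\phi$ be the potential of $h$ on this chart. Choose $\psi\in C^\infty(\IP^N)$ equal to $\phi$ on a much larger ball.

Put $k=N+1$, let $a\in[0,k]$, and let $\ell=m+a$. Near $\overline U$ the weight $h^me^{-a\psi}$ is $e^{-\ell\phi}$. In this way the exponent becomes a real parameter. For real $f_0,\dots,f_k\in C^\infty(\IP^N)$, define
$$\kappa(f_1,\dots,f_k)=\frac{\partial^k}{\partial t_1\cdots\partial t_k}\Big|_{0}\,\rho^{\,a\psi+\sum t_if_i},\qquad
\CC(f_0,\dots,f_k)=\int_Xf_0\,\kappa(f_1,\dots,f_k)\,dV.$$
We extend these multilinearly to complex functions. Steps 1 to 4 establish a uniform expansion, and Step 5 identifies its second coefficient.

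\medskip
{\it Step 1}. Three properties of $\CC$.

(a) {\it The form $\CC$ is symmetric.} Indeed, $\int f_0\rho^v\,dV$ is minus the derivative in the direction $f_0$ of the logarithm of the Gram determinant of a fixed basis.

(b) {\it There are measures $\kappa_x$ on $X^k$ such that}
$$\kappa(f_1,\dots,f_k)(x)=\int f_1(x_1)\cdots f_k(x_k)\,d\kappa_x,\qquad\int e^{c\sqrt m\max_id(x,x_i)}\,d|\kappa_x|\le Cm^n.$$
Let $P$ be the projection for the weight $a\psi$. Then $\rho^{a\psi+v}$ is $e^{-v}$ times the diagonal of the kernel of $(Pe^{-v}P)^{-1}P$. Expanding in $v$, we see that $\kappa(x)$ is a universal combination of terms $g_0(x)\,(Pg_1P\cdots g_lP)(x,x)$, where the $g_j$ are products of the $f_i$. The bound follows from Proposition \ref{local}(1) and Lemma \ref{meanvalue}(1).

The same argument bounds derivatives of any order in the $t_i$ by $Cm^n$, when the $t_i$ and the $f_i$ are bounded. By the Landau-Kolmogorov interpolation inequality, the exponentially small errors from Proposition \ref{local}(2) may therefore be differentiated in the $t_i$, at the cost of decreasing $c$.

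(c) {\it If one $f_i$ is pluriharmonic on $U$ and another is supported in a fixed compact subset of $U$, then $|\CC|\le Ce^{-c\sqrt m}\prod_j\sup|f_j|$.} By (a), we may assume that $f_1$ is real and pluriharmonic and that $f_0$ has compact support. For $\Omega=\iota^{-1}U$, the function $\rho_\Omega$ does not depend on $t_1$, since a pluriharmonic change of weight is a change of frame. Now differentiate Proposition \ref{local}(2).

\medskip
{\it Step 2}. Moments on the regular part. On $X^\circ$ put $\omega_\tau=\omega+\sum_{i=1}^k\tau_i\,dd^cf_i$ and $w_\tau=\log(\omega_\tau^n/\omega^n)$. Define
$$\Psi=\frac{\partial^k}{\partial\tau_1\cdots\partial\tau_k}\Big|_0\,\frac{w_\tau\,\omega_\tau^{n-1}}{2(n-1)!},\qquad\CC^0(f_0,\dots,f_k)=\ell^{\,n-k-1}\int_Xdd^cf_0\wedge\Psi.$$
The form $\Psi$ is pointwise multilinear in $dd^cf_1,\dots,dd^cf_k$. Its coefficients are bounded, since they depend only on $\omega$ and on the tangent space of $X$.

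Let $\beta=(\beta_1,\dots,\beta_k)$, where each $\beta_i$ is a multi-index in $(z,\bar z)$. For $x\in\iota^{-1}U$, consider the monomials $f_i=(z-z(x))^{\beta_i}/\beta_i!$, multiplied by a fixed cutoff equal to $1$ near $\overline U$. With these $f_i$, put
$$M_\beta(x)=\kappa(f_1,\dots,f_k)(x),\qquad\sigma_\beta(x)=\frac{dd^c\Psi}{dV}(x).$$
The form $\Psi$ vanishes at $x$ to order $|\beta|-2k$. So $\sigma_\beta=0$ for $|\beta|=2k+3$. For $|\beta|=2k+2$, both derivatives in $dd^c$ must fall on the $f_i$, so $\sigma_\beta$ is bounded.

\begin{lem}\label{moments}
For $|\beta|=2k+2$ and $|\beta|=2k+3$,
$$\int_{\iota^{-1}U}|M_\beta-\ell^{\,n-k-1}\sigma_\beta|\,dV\le Cm^{n-k-2}\log m.$$
\end{lem}
\begin{proof}
By (b), $|M_\beta|\le Cm^{n-|\beta|/2}$. Fix a large uniform constant $C_1$. By Lemma \ref{radius}, the set $\{m\varrho^2\le C_1\}$ has volume $O(1/m)$, so it contributes $O(m^{n-k-2})$.

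At any other point $x$, choose $r\in[\varrho(x)/2,\varrho(x)]$ such that $\lambda=\ell r^2$ is an integer. On the graph $\Gamma$ of Lemma \ref{radius}, use the coordinate $\zeta=r^{-1}\pr(z-z(x))$. Subtract from $\phi$ its affine part at $z(x)$, restrict to $\Gamma$, and divide by $r^2$. The result is bounded in $C^\infty$ and uniformly strictly plurisubharmonic for $|\zeta|\le\frac12$. After removing a pluriharmonic quadratic and making a bounded linear change, it is $|\zeta|^2+O(|\zeta|^3)$. We glue it to $\log(1+|\zeta|^2)$ by a cutoff at a small uniform radius. This gives a positively curved metric on $\CO_{\IP^n}(1)$, lying in a fixed compact family. On a neighbourhood $\Omega\subset\Gamma$ of $x$ of uniform size in $\zeta$, its $\lambda$-th power agrees with our weight.

Multiply the monomials $f_i$ by $r^{-|\beta_i|}$, and cut them off at a small multiple of the scale $r$. Apart from the factor $r^{-|\beta|}$, this changes $M_\beta(x)$ by $O(m^nr^{|\beta|}e^{-c\sqrt\lambda})$, by (b). The new functions $\tilde f_i$ are bounded in $C^\infty$ in the coordinate $\zeta$. By multilinearity we may treat their real and imaginary parts separately. Let $\tilde\rho$ be the Bergman function on $\IP^n$ at level $\lambda$, with extra weight $\sum t_i\tilde f_i$. Proposition \ref{local}(2) applies to $\Omega$ both in $X$ and in $\IP^n$. Differentiating it gives
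$$M_\beta(x)=r^{|\beta|-2n}\big(\partial_{t_1}\cdots\partial_{t_k}\tilde\rho\,(0)+O(\lambda^ne^{-c\sqrt\lambda})\big).$$

Now put $t_i=\lambda\tau_i$, and form $\omega_\tau$ and $w_\tau$ from the model data. The volume form is fixed and equals $e^{-w_\tau}\omega_\tau^n/n!$. Since $\Ric(\omega_\tau)=\Ric(\omega)-dd^cw_\tau$, the expansion \eqref{tyz} reads
$$\tilde\rho\,dV=\lambda^n\frac{\omega_\tau^n}{n!}+\lambda^{n-1}\big(\Ric(\omega)+dd^cw_\tau\big)\wedge\frac{\omega_\tau^{n-1}}{2(n-1)!}+O(\lambda^{n-2}).$$
As $k>n$, the $k$ derivatives in $\tau$ kill the explicit terms that do not contain $w_\tau$. The remaining explicit term gives $\lambda^{n-1}dd^c\Psi$ for the model data. By homogeneity, its density at $0$ is $\lambda^{n-1}r^{2k+2-|\beta|}\sigma_\beta(x)$. Hence
$$M_\beta(x)=\ell^{\,n-k-1}\sigma_\beta(x)+O\big(m^{n-k-2}\varrho(x)^{|\beta|-2k-4}\big).$$
By Lemma \ref{radius}, the integrals of $\varrho^{-2}$ and $\varrho^{-1}$ over $\{m\varrho^2>C_1\}$ are $O(\log m)$ and $O(1)$ respectively.
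\end{proof}

{\it Step 3}. Vanishing of the lower moments. We call an expression depending on $(X,h,m,a)$ and on test functions {\it negligible} if, for some $p$, it is bounded by $Cm^{n-k-2}\log m$ times the product of their $C^p$-norms. Here $C$ may also depend on a compact subset of $U$ containing the support of one of them.

\begin{prop}\label{anomaly}
For $f_0$ compactly supported in $U$, the difference $\CC-\CC^0$ is negligible, with $p$ depending only on $N$.
\end{prop}
\begin{proof}
Suppose that $f_0$ or $f_1$ has compact support in $U$. In (b), expand $f_1(x_1)\cdots f_k(x_k)$ around the diagonal point $z(x)$ to order $2k+3$. The Taylor remainder contributes $O(m^{n-k-2})$. So, up to a negligible term,
$$\CC=\sum_{|\beta|\le2k+3}\int_XM_\beta\,f_0\,\partial^{\beta_1}f_1\cdots\partial^{\beta_k}f_k\,dV.$$
The form $\CC^0$ is a sum of measures on $U$ paired with products of second derivatives of $f_0,\dots,f_k$. Integrate by parts in $\IC^N$ to remove the derivatives from $f_0$. This gives a sum of the same shape, with distributions as coefficients and $|\beta|\le2k+2$. The coefficients with $|\beta|=2k+2$ arise when both derivatives fall on $f_1,\dots,f_k$, so they are the measures $\ell^{\,n-k-1}\iota_*(\sigma_\beta\,dV)$. By Lemma \ref{moments}, there are therefore distributions $B_\beta$ on $U$ such that, up to a negligible term,
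\begin{equation}\label{normalform}
\CC-\CC^0=\sum_{|\beta|\le2k+1}\la B_\beta,\,f_0\,\partial^{\beta_1}f_1\cdots\partial^{\beta_k}f_k\ra.
\end{equation}
By (c) and the definition of $\CC^0$, this is negligible whenever one of $f_0,\dots,f_k$ is holomorphic or antiholomorphic on $U$ and another one, $f_0$ or $f_1$, has compact support.

Let $\CM$ be the space of families of distributions on $U$, indexed by $(X,h,m,a)$, modulo negligible families. Differential operators with fixed smooth coefficients act on $\CM$. Consider the polynomial with coefficients in $\CM$
$$Q=\sum_\beta B_\beta\prod_{i=1}^k(\xi_i,\eta_i)^{\beta_i},\qquad\xi_i,\eta_i\in\IC^N.$$
We have to show that $Q=0$. Suppose not, and let $Q'$ be its nonzero homogeneous part of highest degree. Put $e_i=\exp(\xi_i\cdot z+\eta_i\cdot\bar z)$ near $\overline U$, for $0\le i\le k$. This function is antiholomorphic if $\xi_i=0$ and holomorphic if $\eta_i=0$.

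First take $f_i=e_i$ for $i\ge1$, with $f_0$ arbitrary. Then \eqref{normalform} shows that $Q$, and hence $Q'$, vanishes on each of the subspaces $\{\xi_i=0\}$ and $\{\eta_i=0\}$.

Next take $f_i=e_i$ for $i\neq1$, and $f_1=g/(e_0e_2\cdots e_k)$ with $g$ an arbitrary test function. Move the derivatives from $g$ to the $B_\beta$. We find that $Q$ vanishes after the substitution
$$\xi_1\mapsto-\partial-\xi_0-\sum_{i\ge2}\xi_i,\qquad\eta_1\mapsto-\bar\partial-\eta_0-\sum_{i\ge2}\eta_i,$$
provided that $\xi_0=0$ or $\eta_0=0$. Here $\partial$ and $\bar\partial$ act on the coefficients. The terms of highest degree in the scalar variables come from $Q'$ and contain no derivatives. Hence $Q'$ also vanishes on $\{\xi_1+\dots+\xi_k=0\}$ and on $\{\eta_1+\dots+\eta_k=0\}$.

All these vanishing properties pass to each component $Q''$ of $Q'$ that is homogeneous in $\xi$ and in $\eta$ separately. A nonzero $Q''$ has degree at least $k$ in each of $\xi$ and $\eta$, and total degree at most $2k+1$. So one of the two degrees, say the one in $\xi$, equals $k$. Then $Q''$ is multilinear in $\xi_1,\dots,\xi_k$. Substitute $\xi_j=-\sum_{i\ne j}\xi_i$ and take the part quadratic in $\xi_i$. This shows that $Q''$ vanishes when $\xi_i=\xi_j$. Thus $Q''$ is an alternating $k$-form on $\IC^N$. Since $k>N$, it is zero, a contradiction.

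The number of differentiations used in this argument is bounded in terms of $N$, and hence so is $p$.
\end{proof}

{\it Step 4}. Summation in $m$. Assume that $\|f\|_{C^p}=1$. Put
$$\mu(m)=\int_Xf\rho_m\,dV,\qquad F(a)=\int_Xf\rho^{a\psi}\,dV.$$
Then $F^{(k)}(a)=\CC(f,\psi,\dots,\psi)$. For $f_1=\dots=f_k=\psi$, the form $\Psi$ is a constant multiple of $\omega^{n-1}$ over $U$. Thus $\CC^0(f,\psi,\dots,\psi)=0$ by Stokes' theorem, and Proposition \ref{anomaly} gives $F^{(k)}=O(m^{n-k-2}\log m)$ on $[0,k]$.

For integers $0\le j\le k$, the weights $h^me^{-j\psi}$ and $h^{m+j}$ agree over $U$. By Proposition \ref{local}(2), $F(j)=\mu(m+j)+O(e^{-c\sqrt m})$. Writing $\nabla\mu(m)=\mu(m+1)-\mu(m)$, we conclude that
$$\nabla^k\mu(m)=O(m^{n-k-2}\log m).$$

Sum this from $m$ to infinity, and repeat $k-n+1$ times in all, subtracting the limit at each stage. The series converge because the exponents are at most $-2$. We obtain a polynomial $\chi$ with
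$$\nabla^{n-1}(\mu-\chi)(m)=O(m^{-1}\log m).$$
Its coefficients are uniformly bounded, since the values $\mu(m_0),\dots,\mu(m_0+k)$ are. Summing $n-1$ times from $m_0$ to $m$, we get $\mu(m)-\chi(m)=O(m^{n-2}(\log m)^2)$.

By Theorem \ref{pointwise}(2), the leading part of $\chi$ is $m^n\int f\,dV$. Hence \eqref{expansion} holds with $\int f\,d\fs_X$ replaced by $\lim_{m\to\infty}\int f\,d\nu_m$, where
$$\nu_m=m^{1-n}(\rho_m-m^n)\,dV.$$

\medskip
{\it Step 5}. The second coefficient. It remains to show, for fixed $X$ and $h$, that $\nu_m\to\fs_X$ weakly. By Theorem \ref{pointwise}, the $\nu_m$ have bounded total variation and $\nu_m\le C\,dV$. Let $\nu$ be the weak limit of a subsequence. We prove that $\nu\le\fs_X$ and that the two measures have the same total mass.

Proposition \ref{local}(2) and \eqref{tyz}, applied to a compact model as in Step 2, give $\nu=\frac12S\,dV$ on $X^\circ$. On the complement, which has volume zero, $\nu\le0$. Let $D$ be a prime divisor in this complement. We bound $\rho_m$ from above near $D$ by rescaling, as in Berman's local Morse inequalities \cite{ber04}.

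Near a general point of $D$, choose coordinates $(w,v)\in\IC^{n-1}\times\IC^{N-n+1}$ on $\IP^N$ in which $\iota$ identifies $D$ with $\{v=0\}$. The $j$-th branch of the normalization has coordinates $(w,\zeta_j)$, and on it $v=\zeta_j^{e_j}a_j(w,\zeta_j)$ with $a_j\neq0$. Filter $\widetilde\CO_X$ by $\min_j\mathrm{ord}_{\zeta_j}/e_j$. Near a general point, $\gr\,\CO_X\subset\gr\,\widetilde\CO_X$ is a graded subbundle over $D$ of corank $\delta_D$. Let $R_x\subset\bigoplus_j\IC[\zeta_j]$ be its fiber at $x\in D$. Then $\CO_X$ is cut out by $\delta_D$ linear equations in the Taylor coefficients with respect to the $\zeta_j$. The coefficients of these equations are holomorphic in $w$, and their parts of highest weight cut out $R_x$ at $x$. This description holds for any choice of $w$. So, for a given $x$, we may assume that the coordinates are centered and orthonormal at $x$.

Rescale $w$ by $m^{-1/2}$ and $\zeta_j$ by $m^{-1/(2e_j)}$. In suitable frames, the weight converges to $e^{-\pi(|w|^2+|v|^2)}$ with $v=a_j(x)\zeta_j^{e_j}$, and the equations converge to their parts of highest weight. By Montel's theorem and Fatou's lemma, the limits of normalized sections lie in the unit ball of the Hilbert tensor product of two spaces. The first is the Fock space of $\IC^{n-1}$, whose Bergman function is $1$. The second is the closure of $R_x$ in the sum of the Fock spaces of the branches. If $\rho_x$ is the Bergman function of the second space, then
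\begin{equation}\label{limsup}
\limsup_{m\to\infty}m^{-n}\rho_m\le\rho_x(\zeta_j)
\end{equation}
pointwise in the rescaled coordinates.

Consider the full Fock space of one branch, with $e=e_j$, and put $u=\pi|v|^2$. The monomials in $\zeta_j$ are orthogonal, and the radial area element is $e\,du$. The Bergman measure is therefore $\sum_{i\ge0}u^{i/e}\exp(-u)\,du/\Gamma(i/e+1)$. For $0\le\alpha<1$ we have
$$\int_0^\infty\Big(\sum_{i\ge0}\frac{u^{i+\alpha}\exp(-u)}{\Gamma(i+\alpha+1)}-1\Big)du=-\alpha.$$
Summing over $\alpha=0,\frac1e,\dots,\frac{e-1}e$, we see that the Bergman measure minus the area has total mass $-(e-1)/2$. Passing to a subspace of codimension $\delta_D$ removes the mass $\delta_D$. Hence $\int(\rho_x-1)=-\gamma_D$, where we integrate over all branches, and $\rho_x\le1$.

Let $g\ge0$ be continuous and supported near a general point of $D$. On the tube $|v|\le Am^{-1/2}$, use \eqref{limsup} and Fatou's lemma. Outside it, use $\nu_m\le C\,dV$. Letting $m\to\infty$ and then $A\to\infty$, we get
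$$\int g\,d\nu\le-\gamma_D\int_Dg\,\frac{\omega^{n-1}}{(n-1)!}+C\int g\,dV.$$
Shrinking the support of $g$ towards $D$ proves that $\nu\le\fs_X$.

It remains to compare the masses. Let $\widetilde X$ be the normalization, and let $R$ be the divisor on $\widetilde X$ with multiplicities $e_j-1$. Choose a resolution $Y\to\widetilde X$ on which $\Lambda^nd\iota$ generates the ideal of a divisor $R_Y$. On $Y$, the form $\omega^n$ is a smooth positive volume form times the squared norm of the section defining $R_Y$. So $\Ric(\omega)$ extends to a smooth form in the class $R_Y-K_Y$. In particular $S$ is integrable, and $(n-1)!\int S\,dV=(R-K_{\widetilde X})\cdot L^{n-1}$. Consequently
$$\fs_X(X)=-\frac1{(n-1)!}\Big(\frac12K_{\widetilde X}\cdot L^{n-1}+\sum_D\delta_D\,D\cdot L^{n-1}\Big).$$
By the asymptotic Riemann-Roch formula for normal varieties \cite[Theorem A.1]{bhj17} and the definition of $\delta_D$, this is the coefficient of $m^{n-1}$ in $\chi(X,L^m)$. That coefficient is $\nu(X)$. Therefore $\nu=\fs_X$, and Theorem \ref{main} is proved. \qed

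\section{Applications}\label{applications}

\subsection{Degenerations}

\begin{proof}[Proof of Corollary \ref{families}]
We may work over a small disc around $0\in\Sigma$ on which the other fibers are reduced. Make a base change whose order is divisible by the multiplicities of $\CX_0$, and normalize. The resulting family $\widetilde\CX$ has reduced fibers; see \cite[Section 2]{ak10}. These fibers $\widetilde X_t$ are branchvarieties with a common Hilbert polynomial. Only the central fiber has changed, and the cycle of $\widetilde X_0$ pushes forward to the cycle of $\CX_0$. If $\CX_0$ is reduced, no base change is needed.

For large $m$, the dimension of the space of sections is constant in both families. By \cite[Theorem 1.1]{wz23}, both fiberwise Bergman kernels are continuous. They agree away from the central fiber. So the kernel of $\CX_0$ pulls back to the ordinary Bergman function of $\widetilde X_0$.

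Put $\fs_t=\iota_*\fs_{\widetilde X_t}$. Then \eqref{expansion} follows from Theorem \ref{main}. It shows that, for smooth $f$, the function $\int f\,d\fs_t$ is a uniform limit of continuous functions of $t$. The $\fs_t$ have bounded total variation, so they are weakly continuous. The bounds for $\log(\rho_m/m^n)$ follow from Theorem \ref{pointwise}(1) and (2). Finally, the normalized Fubini-Study current differs from $\omega$ by $m^{-1}dd^c\log(\rho_m/m^n)$, which is $O(m^{-2})$ on each smooth test form.
\end{proof}

\subsection{The K-energy and Toeplitz operators}

Let $h_\tau=he^{-\tau u}$, $0\le\tau\le1$, be a path in $\SH$, with $u\in C^\infty(\IP^N)$. Let $G_m(\tau)$ be the Gram determinant of a fixed basis of $H^0(X,L^m)$ with respect to $h_\tau^m$ and $dV_\tau$.

\begin{cor}
Uniformly for $X\in\SB$,
$$\log\frac{G_m(0)}{G_m(1)}=m^{n+1}\int_0^1\!\!\int_Xu\,dV_\tau\,d\tau+m^n\int_0^1\!\!\int_Xu\,d\fs_{X,\tau}\,d\tau+O\big(m^{n-1}(\log m)^2\big).$$
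\end{cor}
\begin{proof}
The derivative of $-\log G_m$ is $\int_X(mu-\Delta_\tau u)\rho_m\,dV_\tau$, where $\Delta_\tau u$ is the trace of $dd^cu$ on $X^\circ$. This trace is bounded and has integral zero. By Theorem \ref{pointwise}(2), it contributes $O(m^{n-1})$. Apply Theorem \ref{main} to the other term.
\end{proof}

For smooth $X$, the first coefficient is the Monge-Amp\`ere energy. The second is, up to normalization and a multiple of the first, the Mabuchi K-energy. Thus Donaldson's approximation of the K-energy \cite{don05} holds uniformly along every degeneration, for potentials that are smooth on the ambient space.

\begin{cor}
For Lipschitz functions $f,g$ on $\IP^N$, the Toeplitz operators $T_f=P_mfP_m$ satisfy, uniformly for $X\in\SB$,
$$\|T_fT_g-T_{fg}\|\le C\,\mathrm{Lip}(f)\,\mathrm{Lip}(g)/m.$$
\end{cor}
\begin{proof}
Theorem \ref{pointwise}(3), Lemma \ref{meanvalue}(1) and Schur's test give $\|[P_m,f]\|\le C\,\mathrm{Lip}(f)/\sqrt m$. Moreover $T_{fg}-T_fT_g=[P_m,f](1-P_m)[g,P_m]$.
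\end{proof}

For general measures, this algebra property is known in normalized Schatten norms \cite{fin25}. The estimate above is in the operator norm.

\subsection{A family of conics}\label{conics}

Let $X_t\subset\IP^2$ be the closure of $\{z_1z_2=t\}$, with the Fubini-Study metric. Choose $f$ equal to $|z_1|^2+|z_2|^2$ near the origin.

The sections on $X_0$ are the pairs of sections on the two lines that agree at the node. Hence, on each line,
$$\rho_m=(m+1)\big(1-\tfrac12(1+|z|^2)^{-m}\big).$$
This confirms that $\fs_{X_0}=dV-\delta_0$, where $\delta_0$ is the unit mass at the node. It also gives
$$\int_{X_0}f\rho_m\,dV=(m+1)\int_{X_0}f\,dV-\frac1m+O(m^{-2}).$$

For $t\ne0$, the coefficient of $m^{-1}$ is $\frac13\int_{X_t}S\,\Delta f\,dV$, where $\Delta f=dd^cf/\omega$ \cite{lu00}. We have $S\le2$ on $X_t$, and $S\,dV\to2\,dV-2\delta_0$ by Corollary \ref{families}. Near the origin, $\Delta f=1+O(|z|^2)$ on every $X_t$. Since $\int_{X_0}\Delta f\,dV=0$, this coefficient tends to $-\frac23$ as $t\to0$. On $X_0$ it equals $-1$.

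An expansion with uniform remainder $o(m^{-1})$ would have continuous coefficients, so no such expansion exists. Products with $\IP^{n-1}$ give the same conclusion in every dimension.

The same family shows that the Kodaira Laplacian has no uniform spectral gap. Take a pair of sections on the two lines that do not agree at the node, and interpolate logarithmically across the neck of $X_t$. The result stays at a definite distance from $H^0(X_t,L^m)$, while its $\bar\partial$-energy is $O(1/|\log|t||)$.

\end{document}
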